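\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bx{\mathbf{x}}
\newcommand\bc{\mathbf{c}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fD{\mathfrak{D}}
\newcommand\fP{\mathfrak{P}}
\newcommand\fR{\mathfrak{R}}
\newcommand\fS{\mathfrak{S}}
\newcommand\su{\mathfrak{su}}
\newcommand\sA{\mathscr{A}}
\newcommand\sB{\mathscr{B}}
\newcommand\sC{\mathscr{C}}
\newcommand\sD{\mathscr{D}}
\newcommand\sK{\mathscr{K}}
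\newcommand\sL{\mathscr{L}}
\newcommand\sM{\mathscr{M}}
\newcommand\sN{\mathscr{N}}
\newcommand\sO{\mathscr{O}}
\newcommand\sV{\mathscr{V}}
\newcommand\eps{\varepsilon}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\supp{\operatorname{supp}}
\newcommand\PD{\operatorname{PD}}

\begin{document}

\title{The SO(3)-monopole cobordism formula without gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feehan and Leness showed that, if a gluing hypothesis holds, then the Donaldson invariants of a four-manifold are given by a universal expression in its Seiberg--Witten invariants. We prove their formula without the hypothesis and without describing a neighborhood of the ideal reducible monopoles. The contribution of a Seiberg--Witten moduli space in level $\ell$ of the Uhlenbeck compactification is its Seiberg--Witten invariant times a quantity defined for all four-manifolds. The $(\ell+1)$-fold differences of that quantity under disjoint cut-and-paste operations vanish, and this forces it to be a polynomial in characteristic numbers.
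\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of main results}
Witten \cite{Witten} predicted that the Seiberg--Witten invariants of a four-manifold determine its Donaldson invariants, and Pidstrigach and Tyurin \cite{PT} proposed to compare the two through the moduli space of $\SO(3)$ monopoles. That space is a cobordism between a link of the anti-self-dual connections and links of spaces $M_\fs\times\Sym^\ell(X)$ of ideal Seiberg--Witten monopoles. Its foundations were laid in \cite{FL1,Feehan,Teleman,FL2a,FL2b}. The difficulty lies in the links with $\ell>0$. Feehan and Leness treated them in \cite{FL} and obtained the following formula, subject to a gluing hypothesis \cite[Hypothesis 7.8.1]{FL}. We prove it without that hypothesis.

\begin{mainthm}[$\SO(3)$-monopole cobordism formula]\label{thm:main}
Let $X$ be a closed, connected, oriented, smooth four-manifold with $b_1=0$ and odd $b^+>1$, and write $\chi$, $\sigma$, $Q_X$ for its Euler characteristic, signature, and intersection form. Suppose that $\Lambda,w\in H^2(X;\ZZ)$ and integers $\delta\ge 2m\ge0$ satisfy
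\[
w-\Lambda\equiv w_2(X)\ (\mathrm{mod}\ 2),\quad
\delta\equiv-w^2-\tfrac34(\chi+\sigma)\ (\mathrm{mod}\ 4),\quad
\delta<i(\Lambda):=\Lambda^2-\tfrac14(3\chi+7\sigma).
\]
Then, for $h\in H_2(X;\RR)$ and the class $x$ of a point,
\begin{equation}\label{eq:main}
D^w_X(h^{\delta-2m}x^m)=\sum_{\fs}(-1)^{\frac14(w-\Lambda+c_1(\fs))^2}SW_X(\fs)
\sum_{i=0}^{\min(\ell,[\delta/2]-m)}\bigl(p_{\delta,\ell,m,i}(c_1(\fs),\Lambda)Q_X^i\bigr)(h).
\end{equation}
Here $\fs$ runs over spin$^c$ structures, $\ell=\frac14\bigl(\delta+(c_1(\fs)-\Lambda)^2+\frac34(\chi+\sigma)\bigr)$, and $p_{\delta,\ell,m,i}$ is a homogeneous polynomial of degree $\delta-2m-2i$. Its coefficients are universal functions of $\chi$, $\sigma$, $c_1(\fs)^2$, $\Lambda^2$, $c_1(\fs)\cdot\Lambda$, $\delta$, $m$, and $\ell$.
\end{mainthm}

The corresponding statement for a single link is Theorem \ref{thm:link}. We use no result of \cite{FL}, and the gauge theory that we quote is listed in Section \ref{sec:prelim}. We do not prove the gluing hypothesis itself and, like \cite{FL}, we do not compute the coefficients.

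\subsection{Outline of the argument}
The proof in \cite{FL} builds a neighborhood of $M_\fs\times\Sym^\ell(X)$ from one gluing chart for each stratum of $\Sym^\ell(X)$ and must control all the overlaps. We change the equations instead. A link needs only compactness and transversality to carry a fundamental class, and these survive the addition of bounded lower-order terms.

We first adjoin a section $u$ of the rank-two bundle, which fixes the gauge away from the bubbles. The link pairings then depend only on the homotopy class of the linearized equations at the reducibles. A rotation of that linear operator splits off the factor $SW_X(\fs)$. What remains is a model problem whose linearization is invertible, and which makes sense on every spin$^c$ four-manifold with a line bundle.

Now cut out $\ell+1$ disjoint pieces of $X$ and consider the $2^{\ell+1}$ manifolds obtained by replacing some of them with other pieces. There are only $\ell$ units of charge, so each solution has no bubble near one of the pieces. After adding a small smoothing operator to the model, the solution is \emph{exactly} trivial on that piece. It is therefore also a solution on the manifold where the piece has been replaced, and the alternating sum of the link pairings cancels. An elementary bordism argument finishes the proof.

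\subsection{Earlier work}
The statement of Theorem \ref{thm:main}, the form of the classes in Proposition \ref{prop:duality}, the idea of extending their cocycles, and the final blow-up step come from \cite{FL}. The analogous problem for wall-crossing was posed by Kotschick and Morgan \cite{KoM}; Chen \cite{Chen} approaches it by gluing on a bubble-tree compactification. For projective surfaces there are algebraic counterparts \cite{Mochizuki,GNY}, where universality comes from the method of Ellingsrud, G\"ottsche, and Lehn \cite{EGL}. Tian and Xu \cite{TX} avoid gluing in a different counting problem.

Several of our tools are borrowed. Fixing the gauge by $u$ is the unitary gauge of Higgs theory. Our perturbations are a variant of the holonomy perturbations of \cite{DonOrient,Kronheimer}. Coupling an operator to its adjoint by a mass term is a standard way to localize an index; see \cite{Miyazawa} for a use in gauge theory. Excision by rotation is classical, and was applied to the Seiberg--Witten equations by Bauer \cite{Bauer}. Proposition \ref{prop:poly} with $\ell=1$ is essentially the classification of SKK invariants \cite{KKNO}, and the use of $\ell+1$ disjoint sets is modeled on finite-type invariants and on Weiss's polynomial functors \cite{Weiss}.

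\subsection{Outline of the article}
Section \ref{sec:prelim} collects the quoted results. Section \ref{sec:links} defines link pairings for a class of equations, and Section \ref{sec:SW} deforms the monopole equations to the model within that class. Section \ref{sec:duality} converts intersection numbers into link pairings. Section \ref{sec:comp} contains the cut-and-paste argument and the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}
We recall the cobordism in Section \ref{subsec:cob}, and the facts we need about compactness and orientations in Sections \ref{subsec:uhl} and \ref{subsec:orient}. Cohomology is \v Cech cohomology with real coefficients, and a line bundle and its first Chern class are denoted by the same letter.

\subsection{The moduli space of $\SO(3)$ monopoles}\label{subsec:cob}
Let $X$ be as in Theorem \ref{thm:main}, with a homology orientation. A spin$^u$ structure $\ft$ is a Clifford module $W\otimes E$, where $W$ is the spinor bundle of a spin$^c$ structure $\fs$ and $E$ is Hermitian of rank two. Fix a spin connection on $W$ and a connection $A_L$ on $L=\det E$. An $\SO(3)$ monopole is a unitary connection $A$ on $E$ inducing $A_L$, together with a section $\Phi$ of $W^+\otimes E$, such that
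\begin{equation}\label{eq:monopole}
(F_A^+)_0=\tau(\Phi\otimes\Phi^*)_{00},\qquad D_A\Phi+\vartheta\cdot\Phi=0.
\end{equation}
Here $\tau$ and $\vartheta$ are perturbation parameters. Dividing by gauge transformations of determinant one gives the moduli space $\sM_\ft$, on which the unit scalars act. Put $K=c_1(\fs)$ and
\[
\Lambda=K+L,\qquad \delta=4c_2(E)-L^2-\tfrac34(\chi+\sigma),\qquad n_a=\tfrac14(i(\Lambda)-\delta).
\]
These depend only on $\ft$. The congruences in Theorem \ref{thm:main} provide a $\ft$ with the given $\Lambda$ and $\delta$ and with $L\equiv w\pmod 2$. It can be written as $W\otimes E$ for \emph{every} $\fs$, and then $c_2(E)=\ell$. We write $E_k$ for the bundle with determinant $L$ and $c_2=k$, so that $E_0=\CC\oplus L$. The solutions $(a\oplus(A_L-a),\Psi\oplus0)$ on $E_0$ form the Seiberg--Witten moduli space $M_\fs$, of dimension $2d=\frac14(K^2-2\chi-3\sigma)$. The invariant $SW_X(\fs)$ is the value on $M_\fs$ of the $d$-th power of the Chern class of the base-point circle bundle.

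Suppose that $w$ is \emph{good}, meaning that $w$ mod $2$ has no torsion lift. For generic parameters the following hold.

\smallskip\noindent\textbf{(M1)} \cite{FL1,Feehan,Teleman,FL2a} The space of ideal monopoles is compact and $|\Phi|$ is uniformly bounded on it. It is the disjoint union of three parts. The first is the locus $\Phi=0$. The second consists of finitely many disjoint spaces $M_\fs\times\Sym^\ell(X)$, $\ell\ge0$, where $M_\fs$ is compact and regular and has $\Psi\not\equiv0$. On the third, the \emph{free part}, the equations are transverse, and the moduli space in level $k$ has dimension $2\delta+2n_a-6k$.

\smallskip\noindent\textbf{(M2)} \cite[\S\S3.1--3.3]{FL2b} Let $\Sigma_j$ be surfaces and points in general position. Let $\mu_j$ be the class $\mu(\Sigma_j)=-\frac14p_1/[\Sigma_j]$ of the universal $\SO(3)$ bundle or, if $\Sigma_j$ is a point, possibly the Chern class $\mu_c$ of the line bundle associated with the square of the scalar action. There are neighborhoods $\sN_j$ of $\Sigma_j$ with the following property. Let $\sO_j$ be the set of points in the circle quotient of the free part with no bubble in $\bar\sN_j$. Then $\mu_j$ has a geometric representative $\sV_j$, closed in $\sO_j$, whose dual class in $H^*(\sO_j,\sO_j\setminus\sV_j)$ lifts $\mu_j$. If the degrees sum to $2\delta+2n_a-2$, then
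\[
\sV=\bigcap_j\bigl(\sV_j\cup\sO_j^{\,c}\bigr)
\]
lies in the top level and is a transverse intersection of dimension one. (A total of $k$ bubbles lowers the dimension by $6k$ and releases conditions of codimension at most $4k$.)

\smallskip\noindent\textbf{(M3)} \cite[\S3.4]{FL2b} Let $n_a>0$ and take the product $\mu(h)^{\delta-2m}\mu(x)^m\mu_c^{n_a-1}$. Then $\sV$ meets the link of the locus $\Phi=0$ in $2^{n_a-1}D^w_X(h^{\delta-2m}x^m)$ points. Hence, if $Y_\fs$ are the boundaries, transverse to $\sV$, of small neighborhoods of the spaces $M_\fs\times\Sym^\ell(X)$ in the circle quotient, then
\begin{equation}\label{eq:cobordism}
2^{n_a-1}D^w_X(h^{\delta-2m}x^m)=-\sum_\fs\#(\sV\cap Y_\fs).
\end{equation}
The orientation is Donaldson's orientation $o(w)$ together with the complex orientation for $D_A$.

\subsection{Uhlenbeck compactness}\label{subsec:uhl}
Let $A_n$ be $L^6_1$ connections on $E_k$ inducing $A_L$, with $F^+_{A_n}$ bounded in $L^\infty$. Then along a subsequence there are $\bx\in\Sym^{k'}(X)$ and an $L^6_1$ connection $A$ on $E_{k-k'}$ with the following properties. After bundle isomorphisms, $A_n\to A$ weakly in $L^6_1$ on compact subsets of $X\setminus\bx$. The energy concentrates exactly at $\bx$, and the Chern--Weil forms $c_2(A_n)$ converge as measures to $c_2(A)+\sum_{y\in\bx}\delta_y$. This is the usual consequence of Uhlenbeck's theorems \cite{U1,U2}; see \cite[\S4.4]{DK}, and \cite[\S3]{Kronheimer} for bounded $F^+$.

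\subsection{Excision and orientations}\label{subsec:orient}
Let $X'$ be obtained from $X$ by replacing a codimension-zero piece $U$ with $U'$. Let $\sA$ on $X$ and $\sB$ on $X'$ be elliptic operators that agree on a collar just outside these pieces. Exchanging the pieces gives $\sA'$ on $X'$ and $\sB'$ on $X$. Rotate pairs of sections through an angle that goes from $0$ to $\pi/2$ across the collar. This defines an isomorphism $R$ of section spaces, orthogonal on $L^2$, and $R^{-1}(\sA'\oplus\sB')R-\sA\oplus\sB$ is of lower order and supported in the collar. The straight line between the two operators identifies their determinant lines. We call this identification \emph{excision}.

Put $\sD_A=d_A^*+d_A^+$, acting on $\su(E)$-valued one-forms. Donaldson's addition of instantons \cite[\S3]{DonOrient}, \cite[\S7.1.6]{DK} identifies orientations of $\det\sD_A$, for $A$ on $E_k$, with orientations of $\det\sD_{A_0}$, for $A_0$ on $E_0$, continuously and gauge-invariantly. We use two properties.

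\smallskip\noindent\textbf{(O1)} The orientation $o(L)$ corresponds to the product of the homology orientation and a complex orientation at a split connection on $\CC\oplus L$. Moreover, $o(w)=(-1)^{(w-L)^2/4}o(L)$.

\smallskip\noindent\textbf{(O2)} The identification commutes with excision of a piece with connected complement on which $A=A_0$. Indeed, $A$ can be deformed on the complement to $A_0$ with instantons grafted in small balls there. The identification is then itself an excision in those balls, and excisions in disjoint regions commute.

\section{Links for admissible equations}\label{sec:links}
In this section $X$ is any closed, connected, oriented Riemannian four-manifold with $W$, $L$, and their connections, and $\ell\ge0$ is an integer. We introduce a configuration space in Section \ref{subsec:config} and a class of equations in Section \ref{subsec:adm}. We define their link pairings in Section \ref{subsec:pairing} and give the equations a normal form in Section \ref{subsec:normal}.

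\subsection{Configurations}\label{subsec:config}
Let $\TT$ be the torus of matrices $t=\operatorname{diag}(t_1,t_2)$ acting on $E_0$. A representation of $\TT$ splits into a \emph{neutral} part, fixed by the circle $t_1=1$, and a \emph{charged} part. That circle will always act with weights $0,\pm1$, so it makes the charged part complex. We fix the following data.
\begin{itemize}
\item A closed oriented manifold $P$ on which $t_1$ acts freely and $t_2$ trivially.
\item A smooth family of \emph{backgrounds} $(A_p,\Phi_p)=(a_p\oplus(A_L-a_p),\Psi_p\oplus0)$, $p\in P$, with $a_{tp}=a_p$ and $\Psi_{tp}=t_1\Psi_p$. They need not solve any equation.
\item A first-order equivariant elliptic operator $D'$ between $\TT$-bundles on $X$, a finite-dimensional representation $N$, and a $\TT$-vector bundle $\Xi\to P$. An \emph{auxiliary field} $b$ is an $L^6_1$ section of the source of $D'$ together with a vector in $N$.
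\end{itemize}

A \emph{configuration} of level $k\ge0$ is a tuple $z=(p,A,\Phi,u,b,\bx)$, taken modulo gauge transformations of determinant one. Here $(A,\Phi)$ is an $L^6_1$ pair on $E=E_{\ell-k}$, with $A$ inducing $A_L$, while $u$ is an $L^6_2$ section of $E$ and $\bx\in\Sym^k(X)$. A \emph{stratum} is given by fixing the multiplicities in $\bx$. Where $u\not\equiv0$ the gauge group acts freely, and the strata are Banach manifolds. The torus acts by
\[
tz=(tp,\,gA,\,g\Phi,\,t_1^{-1}gu,\,tb,\,\bx),
\]
where $g$ is any gauge transformation of determinant $t_1t_2$. With $\nabla=\nabla_A-a_p$, put
\[
\fP(z)=\bigl((F_A^+)_0,\ D_A\Phi,\ (\nabla^*\nabla+1)u,\ D'b\bigr),\qquad
\lambda_z=c_2(\nabla)+\sum_{y\in\bx}\delta_y.
\]
The signed measure $\lambda_z$ has total mass $\ell$. Let $F\cong P\times\Sym^\ell(X)$ be the set of configurations $(p,A_p,\Phi_p,\mathbf1,0,\bx)$, where $\mathbf1=(1,0)$. On $F$ we have $\lambda_z=\sum\delta_y$.

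Where $u\ne0$ there is a unique isometry $g_u:E_0\to E$ of determinant one with $g_u\mathbf1=u/|u|$. In this \emph{unitary gauge} the configuration is described by
\[
v=(\theta,b),\qquad \theta=(a,\phi,f)=(g_u^*A-A_p,\ g_u^{-1}\Phi-\Phi_p,\ |u|-1).
\]
These are sections of bundles that do not depend on $E$. The field $j=(\theta,df)$ is a smooth pointwise function of $(u,\nabla u,\Phi)$, because $a\mathbf1=g_u^{-1}\nabla(u/|u|)$ determines $a$. Let $\beta$ be a radial cut-off function with values in $[0,1]$, equal to $1$ for radius at most $\frac14$ and to $0$ for radius at least $\frac12$. Then $\beta(j)$ extends smoothly by zero across the zeros of $u$. The invariant function
\[
\rho(z)=\int_X\bigl(\beta(j)|j|^2+1-\beta(j)\bigr)+\|b\|_{L^2}^2+\bigl(\|\Phi\|_{L^2}^2-\|\Phi_p\|_{L^2}^2\bigr)^2
\]
vanishes exactly on $F$. Fix $0<\rho_0<\operatorname{vol}X$, so that $\rho\le\rho_0$ implies $u\not\equiv0$.

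We say that $z_n\to z$ if $p_n\to p$, $b_n\to b$ uniformly, $\lambda_{z_n}\to\lambda_z$ weakly and, after bundle isomorphisms, $(A_n,\Phi_n,u_n,\nabla u_n)\to(A,\Phi,u,\nabla u)$ uniformly on compact subsets of $X\setminus\bx$.

A \emph{family of paths} is a smooth map $\gamma:B\times[0,1]\to X$, where $B\subset X$ is a closed ball, each $\gamma(\cdot,s)$ is an embedding, and $\gamma(y,1)=y$. Every smooth path belongs to such a family lying near it. Let $u_\gamma(y)$ be the $\nabla$-parallel transport of $u$ along $\gamma(y,\cdot)$, and let $\hat u_\gamma=|u_\gamma|g_{u_\gamma}:E_0\to E$, which is real-linear in $u_\gamma$. For almost every $y$ the path misses $\bx$. Thus $z_n\to z$ implies that $u_\gamma$ converges almost everywhere.

\begin{lem}\label{lem:compact}
A sequence on which $\|\fP\|_{L^\infty}$ and $\rho$ are bounded has a convergent subsequence, along which $\rho$ converges and $\fP$ converges weakly. The set $\sC_C=\{\|\fP\|_{L^\infty}\le C,\ \rho\le\rho_0\}$ is compact and metrizable.
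\end{lem}

\begin{proof}
The Chern--Weil formula bounds the level, so we may assume that it is constant and that $p_n$ and $\bx_n$ converge. Section \ref{subsec:uhl} applies to $A_n$. Kato's inequality and the maximum principle bound $u_n$ in $L^\infty$, and hence $\nabla u_n$ in $L^2$. The Weitzenb\"ock formula on $W^+\otimes E$ involves $F_A$ only through $F_A^+$, so it bounds $\nabla_{A_n}\Phi_n$ in $L^2$, and hence $\Phi_n$ in $L^4$. Elliptic estimates bound $b_n$ in $L^6_1(X)$, and bound $(\Phi_n,u_n)$ in $L^6_1\times L^6_2$ away from the limiting bubble points. These spaces embed compactly in $C^0$ and $C^0\times C^1$, which gives the subsequence. Points are removable for $L^2_1$, so the bounds on $D_A\Phi$ and $(\nabla^*\nabla+1)u$ hold weakly on all of $X$. Therefore $\Phi\in L^6_1$ and $u\in L^6_2$. Dominated convergence and the $L^4$ bound show that $\rho$ converges.

Consider on $\sC_C$ the function $p$ and the pairings of $b$, $\lambda_z$, $\hat u_\gamma^*\hat u_{\gamma'}$, and $\hat u_\gamma^*\Phi$ with smooth sections. They are sequentially continuous. If they agree at two configurations, then matching the maps $\hat u_\gamma$ defines an isomorphism of the bundles that preserves $u$, $\Phi$, and parallel transport. Countably many of them therefore embed $\sC_C$ in a metrizable space.
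\end{proof}

In particular, the sets $\{\rho<\eps\}$ form a basis of neighborhoods of $F$ in $\sC_C$, for $C$ large.

\subsection{Admissible equations}\label{subsec:adm}
\begin{defn}
An \emph{admissible term} $\fR$ assigns to each $z$ with $\rho\le\rho_0$, equivariantly, an element of the target of $\fP$ and a vector in $\Xi_p$, subject to three conditions.
\begin{enumerate}
\item It is uniformly bounded in $L^\infty$.
\item On each stratum it is a smooth map to $L^\infty$, for the $C^0$ norm on $(A,\Phi,b)$ and the $C^1$ norm on $u$.
\item If $z_n\to z$ in some $\sC_C$, then $\fR(z_n)\to\fR(z)$ almost everywhere.
\end{enumerate}
We call $\fS=\fP+\fR$ an \emph{admissible equation} if, in addition, it does not involve $\bx$, it vanishes on $F$, and its linearization $\sL_p$ with respect to $v$ at each background is invertible on neutral fields.
\end{defn}

For any admissible term, the zeros of $\fP+\fR$ form a closed subset of some $\sC_C$. After gauge fixing, the derivative differs by compact and finite-dimensional terms from a triangular operator with diagonal entries $\sD_A$, $D_A$, $\nabla^*\nabla+1$, and $D'$. It is therefore Fredholm, and for fixed $\bx$ its index drops by $6$ with each level. In the top level, addition of instantons and the complex structure of $D_A$ identify its orientations with those of $\det TP\otimes\det\sL_p$. This line is oriented, since $\sL_p$ is invertible on neutral fields and complex-linear on charged fields. We always use this orientation.

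We call $z$ \emph{abelian on} an open set $\Omega$ if $b$ is neutral there (including its $N$-component) and $E|_\Omega$ has a parallel line subbundle containing $u$ and $\Phi$. We omit $\Omega$ when it is $X$.

\begin{lem}\label{lem:isolated}
The torus acts freely on non-abelian configurations with $u\not\equiv0$. An admissible equation has no abelian zero with $0<\rho\le\eps$ if $\eps$ is small, and this holds uniformly in compact families.
\end{lem}

\begin{proof}
If $t\ne1$ fixes $z$, then $t_1=1$ and there is a parallel $g$ of determinant $t_2$ fixing $u$ and $\Phi$. Its $1$-eigenspace is a parallel line bundle, and $b$ is neutral, so $z$ is abelian.

Let $z_n$ be abelian zeros converging to a point of $F$. The trace-free curvature of $A_n$ is an ordinary closed two-form, bounded in $L^2$, with bounded self-dual part. It is thus bounded in $L^6$, and no energy concentrates. By the proof of Lemma \ref{lem:compact}, the fields converge to the background on all of $X$. Hence $v_n$ is globally defined and neutral, and $(j_n,b_n)\to0$ uniformly. The equation gives $\|\sL_{p_n}v_n\|_{L^6}=o(\|v_n\|)$, with the $L^6_1$ norm on $(a,\phi,b)$ and the $L^6_2$ norm on $f$. Invertibility forces $v_n=0$ for large $n$.
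\end{proof}

\subsection{Perturbations and link pairings}\label{subsec:pairing}
A \emph{test function} $k(z)\in\CC$ is the Hermitian $L^2$ pairing of a fixed smooth section with $u_\gamma\wedge u$, with $u_\gamma\wedge\Phi$, or with a charged weight component of $b$. It transforms by a character $t_1^nt_2$, so $\TT$ acts freely at $(p,k(z))$ whenever $k(z)\ne0$. A \emph{basic perturbation} is a term
\[
\pi(z)=\frac{\hat u_{\gamma'}}{1+|u_{\gamma'}|^2}\cdot\varsigma(p,k(z)).
\]
Here $\varsigma$ is a smooth, compactly supported, equivariant map on $P\times\CC$. Its values consist of a vector in $\Xi_p$ and an element of a fixed finite-dimensional space of smooth sections of the target for $E_0$, supported in the ball of $\gamma'$. A map $g:E_0\to E$ acts on $\su(E_0)$ by $\xi\mapsto g\xi g^*$, on $E_0$ and $W^-\otimes E_0$ directly, and as the identity on the other components. Basic perturbations are admissible terms. The \emph{carrier} of $\pi$ is the compact union of the paths and supports used to define it.

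\begin{lem}\label{lem:span}
Let $\Omega$ be connected and open, with $u|_\Omega\not\equiv0$. Then $z$ is abelian on $\Omega$ if and only if all test functions carried by $\Omega$ vanish at $z$. If it is not, the values at $z$ of the basic perturbations carried by $\Omega$ span a dense subspace of the sum of $\Xi_p$ and the $L^6$ sections of the target over $\Omega$.
\end{lem}

\begin{proof}
Suppose that the test functions vanish, and choose $y\in\Omega$ with $u(y)\ne0$. All parallel transports of $u$ to $y$ are multiples of $u(y)$. So $u(y)$ generates a parallel line bundle containing $u$. It contains $\Phi$ because every $u_\gamma\wedge\Phi$ vanishes, and $b$ is neutral. The converse is clear. If some $k(z)\ne0$, then $\varsigma(p,k(z))$ can be prescribed freely, and near each point of $\Omega$ some $\hat u_{\gamma'}$ is invertible.
\end{proof}

Let $\fS$ be admissible and $\eps$ small. The abelian configurations form a closed subset of $\sC_C$, by Lemma \ref{lem:span}. By Lemma \ref{lem:isolated} and compactness, $\fS+\pi$ has no abelian zero with $\rho$ near $\eps$ if the admissible term $\pi$ is small in $L^\infty$. Countably many basic perturbations suffice in Lemma \ref{lem:span}, and their sums with rapidly decreasing coefficients form a Banach space of admissible terms. By the Sard--Smale theorem, a generic such $\pi$ makes all non-abelian zeros transverse in their strata. Move $\eps$ slightly to a regular value of $\rho$ on each stratum, and define the \emph{link}
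\[
Y=\{z:\ \fS(z)+\pi(z)=0,\ \rho(z)=\eps\}/\TT.
\]
It is compact and metrizable. Its top level $Y^0$ is open and is an oriented manifold, of dimension $n$ say; the two topologies on $Y^0$ agree by elliptic estimates. The strata of level $k$ have dimension at most $n-6k+4k$. By the countable sum theorem, $Y\setminus Y^0$ has covering dimension at most $n-2$. Hence $H^n(Y)=H^n_c(Y^0)$, and $Y$ has a fundamental class.

Let $\nu_1,\nu_2\in H^2(Y)$ be the Chern classes of the line bundles associated with $t_1$ and $t_2$. The compact polyhedron $\Sym^\ell(X)$ is a neighborhood retract in any bounded set of measures containing it. Applying a retraction to $\lambda_z$ gives a map $r$ from a neighborhood of $F$ in $\sC_C$ to $\Sym^\ell(X)$, and two choices are homotopic near $F$. The \emph{link pairing} is
\[
I(\alpha)=\langle r^*\alpha,[Y]\rangle,\qquad\alpha\in H^*(\Sym^\ell(X))[\nu_1,\nu_2].
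\]

\begin{prop}\label{prop:homotopy}
The pairing $I$ is the same for all small $\eps$ and all sufficiently small admissible terms $\pi$ for which the link is transverse. It is unchanged by smooth homotopies of admissible equations, in which the metric, connections, backgrounds, and $D'$ may vary. In particular, it depends on $\fS$ only through $\sL$.
\end{prop}

\begin{proof}
Join two choices by a path, and add generic basic perturbations in its interior. The parametrized link is compact. Its top level is an oriented cobordism between the top levels of the two links, and the remainder has dimension at most $n-1$. A class of degree $n$ therefore lifts to a compactly supported class on the cobordism, and Stokes' theorem applies. Two admissible equations with the same linearization are joined by a straight line of admissible equations.
\end{proof}

\subsection{A normal form}\label{subsec:normal}
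Identify $E_0$ with $\su(E_0)\oplus\RR$ by $(\xi,s)\mapsto(\xi+s)\mathbf1$. In the unitary gauge,
\[
\nabla^*\nabla u=\bigl((1+f)d_{A_p}^*a+\Delta f\bigr)\mathbf1+(\text{a pointwise function of }j).
\]
Let $\Gamma_u$ act on the first two components of the target by $g_u$, and on the third by $(\xi,s)\mapsto g_u(|u|\xi+s)\mathbf1$. Where $u\ne0$, the first three components of $\fP$ are then
\[
\Gamma_u\bigl(\sL^0_p\theta+\mathfrak n(j)\bigr),\qquad
\sL^0_p\theta=(d^+_{A_p}a,\ D_{A_p}\phi,\ d^*_{A_p}a,\ \Delta f),
\]
with $\mathfrak n$ a smooth pointwise function.

Let $\sL_p=\sL^0_p\oplus D'+(M_1,M_2)$ be an equivariant family that is invertible on neutral fields. Here each $M_i$ is a bundle map plus an operator with smooth kernel, $M_1$ takes values in the target of $\sL^0_p$, and $M_2$ in the remaining components. Put $\bar v=(\beta(j)\theta,\beta(b)b)$ and
\begin{equation}\label{eq:normal}
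\fS_\sL=\fP+\bigl(\beta(j)\Gamma_u(M_1\bar v-\mathfrak n(j)),\ M_2\bar v\bigr).
\end{equation}
This is an admissible equation with linearization $\sL$. So every such family has a link pairing $I_\sL$, invariant under homotopies of such families. The equation \eqref{eq:normal} is exactly linear where the fields are small: if $|j|,|b|<\frac14$ on an open set, and $\sL v$ there depends only on $v$ there, then $\fS_\sL=\sL v$ on that set in the trivialization $\Gamma_u$.

\section{Link of an ideal Seiberg--Witten moduli space}\label{sec:SW}
We return to the setting of Section \ref{subsec:cob} and fix $\fs$ with $\ell\ge0$ and $M_\fs$ non-empty. We write \eqref{eq:monopole} as an admissible equation in Section \ref{subsec:asadm} and deform it to the model in Section \ref{subsec:model}.

\subsection{The monopole equations in admissible form}\label{subsec:asadm}
Let $P$ be the space of Seiberg--Witten solutions $(a,\Psi)$ with $d^*a=0$, which we use as backgrounds. Since $b_1=0$, it is the base-point circle bundle of $M_\fs$.

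The map $[a,\Psi]\mapsto\Psi\otimes\Psi^*$ embeds $M_\fs$. Indeed, $\Psi\otimes\Psi^*$ determines $d^+a$, and hence $a$. It determines $\Psi$ up to a phase function, which is locally constant on $\{\Psi\ne0\}$ by the Dirac equation and then constant by unique continuation. The same argument applies to tangent vectors. Composing with a projection to a large finite-dimensional space of smooth sections gives an embedding $\iota$ of $M_\fs$ in a Euclidean space. Define $\iota(\Phi)$ for any spinor by projecting $\operatorname{Tr}_E(\Phi\otimes\Phi^*)$. Let $\Xi_p=T_{[p]}M_\fs$, and let $\kappa_p(\Phi)\in\Xi_p$ be the tangential part of $\iota(\Phi)-\iota(\Phi_p)$.

With no auxiliary field, adjoin to \eqref{eq:monopole} the equations
\begin{equation}\label{eq:extra}
\nabla^*\nabla u+|\Psi_p|^2u=\langle\Phi,\Psi_p\rangle_{W^+},\qquad\kappa_p(\Phi)=0.
\end{equation}
Write the system as $\fP+\fR=0$. Multiply the pointwise terms of $\fR$ by a compactly supported function of $\omega=|\Phi|^2+|u|^2$ that equals $1$ for $\omega\le2+\max|\Psi_p|^2$. Call the result $\fS_\fs$.

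\begin{lem}\label{lem:monopole}
The equation $\fS_\fs$ is admissible. Near $F$, its zero set modulo $\TT$ is a neighborhood of $M_\fs\times\Sym^\ell(X)$ in the circle quotient of the ideal monopoles, and it is transverse off $F$. Its orientation is $o(L)$, up to a sign depending only on $\chi$, $\sigma$, $K^2$, $K\cdot L$, $L^2$.
\end{lem}

\begin{proof}
With $\theta'=(a,\phi)$, the linearization at a background is
\begin{equation}\label{eq:lin}
\bigl(\fD_p\theta',\ (\Delta+|\Psi_p|^2)f-\operatorname{Re}\langle\phi,\Phi_p\rangle,\ \kappa_p'\theta'\bigr).
\end{equation}
Here $\fD_p$ consists of the linearization of \eqref{eq:monopole} and the $\su(E_0)$-part of the equation for $u$. On an infinitesimal gauge transformation $\xi$, that part equals $-(\Delta_{A_p}+|\Psi_p|^2)\xi$, so it is a gauge-fixing condition. Since $M_\fs$ is regular, the neutral part of $\fD_p$ is onto with kernel $T_{[p]}M_\fs$, on which $\kappa'_p$ is the identity. Thus $\fS_\fs$ is admissible.

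Take an ideal monopole near $M_\fs\times\Sym^\ell(X)$. By the tubular neighborhood theorem, $\kappa_p(\Phi)=0$ has a unique nearby solution $[p]$, and it is nondegenerate. By Kato's inequality, $\nabla^*\nabla+|\Psi_p|^2$ is invertible for every $A$, with a uniform $L^\infty$ bound on its inverse. So \eqref{eq:extra} determines $u$ as well. This lift is continuous, by Lemma \ref{lem:compact} and uniqueness.

We check that the cut-off is inactive near $F$. Consider solutions, with or without the cut-off, that converge to a point of $F$. The Weitzenb\"ock formula gives $\Delta\omega\le C(1+\omega)$ weakly. On a ball of small radius $s$ about a limiting bubble point, the maximum principle gives
\[
\sup\omega\le\sup\nolimits_{\partial}\omega+C's^2(1+\sup\omega).
\]
Outside these balls $\omega$ converges uniformly, so $\limsup\,\sup_X\omega\le1+\max|\Psi_p|^2$.

Transversality now follows from (M1). The statement about orientations follows from (O1), because reversing a complex structure changes an orientation by the parity of a complex index.
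\end{proof}

We may therefore take $Y_\fs$ in \eqref{eq:cobordism} to be the link of $\fS_\fs$ with $\pi=0$ and generic small $\eps$. We write $I_\fs$ for its link pairing.

\subsection{The model}\label{subsec:model}
Let $X$, $W$, $L$ be arbitrary, as in Section \ref{sec:links}, and fix integers $\ell,d\ge0$ and $n',n''$. Take $P=S^{2d+1}$, with the constant background $a_p=0$, $\Psi_p=0$, whose connection we call $A_0$. Put $\fD=\sD_{A_0}\oplus D_{A_0}$ and let $b$ be a section of its target. For $T>0$, and with the components of the target listed so as to match those of the source, define
\begin{equation}\label{eq:model}
\sK(\theta',f,b)=\bigl(T\theta'-\fD^*b,\ (\Delta+T)f,\ \fD\theta'+Tb\bigr).
\end{equation}
Then
\begin{equation}\label{eq:positive}
\langle\sK v,v\rangle_{L^2}=T\|v\|_{L^2}^2+\|df\|_{L^2}^2,
\end{equation}
and likewise for the adjoint, so $\sK$ is invertible. Let $N$ and $\Xi$ be the representations without common summand such that $N-\Xi=n'[t_2/t_1]+n''[t_2]$. The \emph{model pairing} $I_{\mathrm{mod}}$ is the link pairing of the sum of $\sK$ and the zero map $N\to\Xi$. By Proposition \ref{prop:homotopy}, it does not depend on $T$, the metric, or the connections.

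\begin{prop}\label{prop:reduce}
Let $2d=\dim M_\fs$, $n'=-L^2-\frac12(\chi+\sigma)$, and $n''=\frac18((K+2L)^2-\sigma)$. Then $I_\fs=\pm SW_X(\fs)\,I_{\mathrm{mod}}$, with a sign depending only on these integers.
\end{prop}

\begin{proof}
An auxiliary field that obeys a decoupled invertible linear equation may be added or removed. Indeed, perturbations that ignore the field give the same link, and the cut-off in $\bar v$ is inactive on auxiliary fields near $F$. Similarly, suppose that a charged auxiliary field obeys a decoupled linear equation independent of $p$. Then it may be replaced by the kernel and cokernel, added to $N$ and $\Xi$: use perturbations that factor through these spaces.

Deform the middle entry of \eqref{eq:lin} linearly to $(\Delta+T)f$. Introduce auxiliary fields $c$ and $b$ in the source and target of $\fD_p$. Leaving the entry for $f$ aside, consider for $0\le s\le\pi/2$ the operator with components
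\begin{gather*}
\fD_p\theta'+T(\sin s)b,\qquad \fD_pc+T(\cos s)b,\\
-\fD_p^*b+T\bigl((\sin s)\theta'+(\cos s)c\bigr),\qquad
\kappa'_p\bigl((\cos s)\theta'-(\sin s)c\bigr).
\end{gather*}
At $s=0$ this is $(\fD_p,\kappa_p')$ plus a decoupled invertible system for $(c,b)$. For other $s$ it is obtained from that one by rotating $(\theta',c)$ and the first two components. So it is always invertible on neutral fields.

At $s=\pi/2$ the field $c$ decouples. Its neutral part obeys an invertible equation, and we remove it together with $TM_\fs$. The fields $(\theta',f,b)$ obey \eqref{eq:model} with $\fD_p$ in place of $\fD$. Now scale $(a_p,\Psi_p)$ to zero and deform $\fD_p$ linearly to $\fD$; the identity \eqref{eq:positive} persists. The charged part of $\fD$ is the sum of $d^*+d^+$ coupled to $L$ and the Dirac operator on $W\otimes L$. These have characters $t_2/t_1$ and $t_2$, and complex indices $n'$ and $n''$. After a finite-rank deformation each is injective or surjective, and we replace the charged part of $c$ by $N$ and $\Xi$.

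We have reached the model, but with $P$ in place of $S^{2d+1}$. Choose an equivariant map $P\to S^{2d+1}$. The induced map $M_\fs\to\CC\PP^d$ has degree $\pm SW_X(\fs)$. After composition with a generic unitary matrix, it is transverse to the projections of all strata of a model link $Y$. The pulled-back perturbation is then transverse, with link $M_\fs\times_{\CC\PP^d}Y$. This maps to $Y$ with degree $\pm SW_X(\fs)$, compatibly with $r$, $\nu_1$, and $\nu_2$.
\end{proof}

\section{Cohomology and duality}\label{sec:duality}
We now express the terms of \eqref{eq:cobordism} through $I_\fs$. For a homology class $\Sigma$ of $X$, let $S(\Sigma)\in H^*(\Sym^\ell(X))$ be the class whose pullback to $X^\ell$ is $\sum_i\operatorname{pr}_i^*\PD[\Sigma]$. Put $\nu=\nu_2-\nu_1$.

\begin{prop}\label{prop:duality}
Let $h$ be integral, and let $\sV$ in \textup{(M2)} represent $\mu(h)^k\mu(x)^m\mu_c^{n}$. For small generic $\eps$, and with the orientation of Section \ref{sec:links},
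\[
\#(\sV\cap Y_\fs)=I_\fs\Bigl(\bigl(S(h)-\tfrac12\langle L,h\rangle\nu\bigr)^k\bigl(S(x)-\tfrac14\nu^2\bigr)^m\mu_c^{n}\Bigr),
\]
where $\mu_c=\pm(\nu_1+\nu_2)$, with a sign fixed by convention.
\end{prop}

Let $\EE$ be the universal rank-two bundle over the complement of the bubble points in $Y_\fs\times X$, normalized so that $u$ is a section of it. The formula for the $\TT$-action gives $c_1(\EE)=\nu+L$. It also gives the expression for $\mu_c$, since a scalar $g$ has $g^2=t_1t_2$. From now on $\sO_j$ and $\sV_j$ denote their intersections with $Y_\fs$.

\begin{lem}\label{lem:c2}
For small $\eps$, we have $c_2(\EE)/[\Sigma_j]=r^*S(\Sigma_j)$ in $H^*(\sO_j)$.
\end{lem}

\begin{proof}
We omit the index $j$. Cover $\Sym^\ell(X)$ by finitely many open sets $G_a$, such that every element of $\bar G_a$ is supported in the interior of a set $B_a$. We take $B_a$ to be a finite disjoint union of closed, strongly convex balls of diameter less than $\operatorname{dist}(\Sigma,X\setminus\sN)$. Put
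\[
Z_z=\bigcap_{a:\ r(z)\in G_a}B_a,\qquad Z=\{(z,y)\in\sO\times X:\ y\in Z_z\}.
\]
Each $Z_z$ is a finite disjoint union of compact convex sets, and contains a neighborhood of uniform size of the support of $r(z)$. Also $Z_{z'}\subset Z_z$ for $z'$ near $z$. It follows that $Z$ is closed, and that the union $Z^\circ$ of those components of fibers that lie in $\sN$ is open in $Z$. Hence $\Omega=(\sO\times\sN)\setminus(Z\setminus Z^\circ)$ is an open neighborhood of $\sO\times\Sigma$ in which $Z^\circ$ is closed.

Let $\varpi:\Omega\to\sO$ be the projection. Poincar\'e--Verdier duality along its fibers \cite[\S\S3.1, 3.3]{KS} gives
\[
H^4(\Omega,\Omega\setminus Z^\circ)=\Hom(R\varpi_!\RR_{Z^\circ},\RR_\sO).
\]
The components of the fibers of $Z^\circ$ are compact and contractible, so $R\varpi_!\RR_{Z^\circ}$ is a sheaf in degree zero. A map of sheaves is determined by its stalks. Thus a class in this group is determined by the numbers that it assigns to the components of the fibers.

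For small $\eps$ the zeros of $u$ lie in $Z_z$, so there are two such classes. One is the Euler class of $\EE$ relative to $u$, which counts the zeros of $u$ in each component. The other is the pullback of the class on $\Sym^\ell(X)\times X$ given by the sum of the Thom classes of the $\ell$ diagonals in $X^\ell\times X$, which counts the points of $r(z)$.

These counts agree for small $\eps$. To see this, let $z_n\to(p,\bx)\in F$ with $z_n\in\sO$. Small fixed balls about the points of $\bx$ eventually lie in $Z_{z_n}$ and contain $r(z_n)$ and the zeros of $u_n$. For such a ball in $\sN$, let $\psi$ be a bump function equal to $1$ near the center. Then $\int\psi\,d\lambda_{z_n}$ differs from the signed number of zeros in the ball by the integral of $d\psi$ against the Chern--Simons form of $a_n$. This tends to zero, since $a_n\to0$ uniformly on $\supp d\psi$ and the curvature is bounded in $L^2$. So both counts eventually equal the multiplicity of the center in $\bx$.

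The two classes are therefore equal. Restrict to $\sO\times\Sigma$ and take the slant product.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:duality}]
We have $-\frac14p_1(\su(\EE))=c_2(\EE)-\frac14c_1(\EE)^2$. By Lemma \ref{lem:c2}, each factor $\bar\mu_j\in H^*(Y_\fs)$ in the statement restricts to $\mu_j$ on $\sO_j$. It therefore lifts to $H^*(Y_\fs,\sO_j\setminus\sV_j)$. On $\sO_j$ the lift differs from the dual class of $\sV_j$ by the coboundary of a class on $\sO_j\setminus\sV_j$, and we correct the lift by the coboundary of that same class. The product of the corrected lifts is supported on $\sV\cap Y_\fs$. By (M2) this is a finite transverse intersection in the top level, so the product evaluates to the intersection number.
\end{proof}

\section{Computation of the intersection numbers}\label{sec:comp}
The aim of this section is the following result, from which Theorem \ref{thm:main} follows quickly.

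\begin{thm}\label{thm:link}
In the setting of Section \ref{subsec:cob}, let $h$ be integral and let $\sV$ represent $\mu(h)^k\mu(x)^m\mu_c^n$, where $k+2m+n=\delta+n_a-1$. With the orientation $o(L)$,
\[
\#(\sV\cap Y_\fs)=SW_X(\fs)\sum_{i=0}^{\min(\ell,[k/2])}q_i\bigl(\langle K,h\rangle,\langle\Lambda,h\rangle\bigr)\,Q_X(h)^i.
\]
Here $q_i$ is homogeneous of degree $k-2i$, and its coefficients are universal functions of $\chi$, $\sigma$, $K^2$, $K\cdot\Lambda$, $\Lambda^2$, $\delta$, $k$, and $m$.
\end{thm}

We prove a cut-and-paste identity for the model in Section \ref{subsec:cut}, solve that identity in Section \ref{subsec:poly}, and assemble the proofs in Section \ref{subsec:proofs}.

\subsection{Cutting and pasting}\label{subsec:cut}
A \emph{decorated manifold} is a compact oriented four-manifold with a spin$^c$ structure and two line bundles $L$ and $H$. A \emph{modification} $\fm$ of a connected decorated manifold replaces a compact codimension-zero piece $U$ of its interior by a decorated piece $U'$ with the same boundary collar. We require the complement of $U$ to be connected and non-empty, and the result to be connected. Modifications are \emph{independent} if their pieces are disjoint and the complement of their union is connected. For a subset $\mathsf S$ of an independent family, let $X_{\mathsf S}$ be the result of performing the modifications in $\mathsf S$.

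\begin{defn}
A real-valued invariant $J$ of closed connected decorated manifolds has \emph{order at most $\ell$} if $\sum_{\mathsf S}(-1)^{|\mathsf S|}J(X_{\mathsf S})=0$ for every family of $\ell+1$ independent modifications.
\end{defn}

\begin{prop}\label{prop:order}
Fix $\ell$, $d$, $n'$, $n''$, and a monomial $\alpha$ in $\nu_1$, $\nu_2$, $S(\PD[H])$, and $S(x)$. Then $J(X)=I_{\mathrm{mod}}(\alpha)$ has order at most $\ell$.
\end{prop}

\begin{proof}
Index the modifications by $i=0,\dots,\ell$. Choose metrics and connections on the common part and on each piece, and write $U_i$ for whichever $i$-th piece is present. In the common part choose disjoint collars adjoining the pieces. Choose functions $\psi_i,\eta_i,\zeta_i$ with values in $[0,1]$ that vary only in the $i$-th collar, on three disjoint intervals. Moving toward $U_i$, first $\psi_i$ rises from $0$ to $1$, then $\eta_i$ rises from $0$ to $1$, and then $\zeta_i$ falls from $1$ to $0$, before the collar ends.

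\smallskip\noindent\emph{Step 1: a smoothing term.}
Let $G$ be the inverse of $\sK$ on $X_\varnothing$, and put
\[
C_i=[\sK,\zeta_i]\,G\,[\sK,\eta_i],\qquad\sL=\sK-\sum_iC_i.
\]
The two commutators have disjoint supports in the $i$-th collar. So $C_i$ has a smooth kernel supported in that collar, and it defines the same operator on every $X_{\mathsf S}$. The commutators do not depend on $T$ and differentiate only the $f$-component, while $\|G\|\le1/T$ on $L^2$. Hence
\[
|\langle C_iv,v\rangle|\le\mathrm{const}\cdot T^{-1}\bigl(\|v\|_{L^2}^2+\|df\|_{L^2}^2\bigr).
\]
By \eqref{eq:positive}, we can fix $T$ so that $\sK-s\sum C_i$ is invertible for $0\le s\le1$ on every $X_{\mathsf S}$. We may then compute $J(X_{\mathsf S})$ with the equation $\fS_\sL$ of \eqref{eq:normal}.

Since $\zeta_i=1$ near $\supp d\eta_i$ and $\eta_i=1$ near $\supp d\zeta_i$, we have
\begin{equation}\label{eq:shield}
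\eta_i\sL v=\eta_i\sK v-C_iv=\sK\bigl(\eta_iv-\zeta_iG[\sK,\eta_i]v\bigr).
\end{equation}
The first term in parentheses is supported in the collar and $U_i$, and the second vanishes near $U_i$. Both are therefore sections over $X_{\mathsf S\cap\{i\}}$, where $\sK$ is invertible. We conclude that
\begin{equation}\label{eq:vanish}
\sL v=0\text{ on }\supp\eta_i\quad\Longrightarrow\quad v=0\text{ on }\{\zeta_i=0\}\supset U_i.
\end{equation}

\smallskip\noindent\emph{Step 2: vacant pieces.}
Fix $c$ with $\ell/(\ell+1)<c<1$, and put $e_i(z)=\int\psi_i\,d\lambda_z$. Call $i$ \emph{vacant} for $z$ if $e_i(z)\le c$. Fix $C$ so that $\sC_C$ contains the zeros of all perturbations of $\fS_\sL$ of size at most $1$. For small $\eps$, every $z\in\sC_C$ with $\rho(z)\le2\eps$ has two properties.
\begin{enumerate}
\item[(a)] Some $e_i(z)$ is less than $c$.
\item[(b)] If $i$ is vacant, then on $\{\psi_i=1\}$ there is no bubble point and $|j|,|b|<\frac14$. Thus $\fS_\sL=\sL v$ near $\supp\eta_i$.
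\end{enumerate}
Both follow from Lemma \ref{lem:compact}. Indeed, on $F$ we have $\sum e_i\le\ell$, and $e_i\le c$ implies that $\bx$ misses $\{\psi_i=1\}$.

\smallskip\noindent\emph{Step 3: compatible perturbations.}
Let $\varphi$ be a bounded smooth function that is zero on $(-\infty,c]$ and positive elsewhere. Given a basic perturbation $\pi$ on $X_{\mathsf S}$, let $\mathsf I$ be the set of $i$ such that its carrier meets $\supp\eta_i$. We use $\pi\prod_{i\in\mathsf I}\varphi(e_i)$ on every $X_{\mathsf S'}$ with $\mathsf S'\cap\mathsf I=\mathsf S\cap\mathsf I$, and zero on the others. Sums of these terms perturb all $2^{\ell+1}$ equations at once. When $i$ is vacant, the terms whose carriers meet $\supp\eta_i$ vanish together with their derivatives.

These terms suffice for transversality. Let $z$ be a non-abelian zero with $\rho\le2\eps$, and let $\Omega$ be the complement of the sets $\supp\eta_i$ with $i$ vacant. It is connected, and $u|_\Omega\not\equiv0$ by (b). Suppose that $z$ were abelian on $\Omega$. For vacant $i$, the charged part of $v$ on $\{\psi_i=1\}$ would be supported in $\supp\eta_i$, and its extension by zero would lie in $\Ker\sL=0$. Then $z$ would be abelian on $X$, which it is not. So Lemma \ref{lem:span} provides a dense set of directions over $\Omega$, all with positive factors $\varphi(e_i)$. Over $\supp\eta_i$, for vacant $i$, the derivative of the equation is $\sL$. It attains any prescribed values there: solve on $X_{\mathsf S}$, and cut the solution off inside $\{\psi_i=1\}$. Thus the derivative of the universal equation is onto.

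By the Sard--Smale theorem, one generic small perturbation and one generic $\eps$ define transverse links $Y_{\mathsf S}$ for all $\mathsf S$.

\smallskip\noindent\emph{Step 4: transplanting solutions.}
Let $z\in Y_{\mathsf S}$ with $i$ vacant, and let $\mathsf S'$ differ from $\mathsf S$ only in $i$. By (b) and \eqref{eq:vanish}, $z$ equals the background near $U_i$. Replace the piece, and extend $z$ by the background to a configuration $z'$ on $X_{\mathsf S'}$. This preserves $\rho$, $\lambda_z$, and every term of the perturbed equation. So $z\mapsto z'$ is a homeomorphism between the subsets $\{e_i\le c\}$ of $Y_{\mathsf S}$ and $Y_{\mathsf S'}$. It is a diffeomorphism on the top level of $\{e_i<c\}$.

We claim that it preserves orientation there. Let $\sA$ and $\sA'$ be the derivatives of the perturbed equations at $z$ and $z'$, in the unitary gauge near $\supp\eta_i$. Excise along a part of the collar where $\zeta_i=0$, comparing $\sA\oplus\sK_{X_{\mathsf S'}}$ with $\sA'\oplus\sK_{X_{\mathsf S}}$. The homotopy is $\sA\oplus\sK+sB$, where $B=R^{-1}[\sK,R]$.

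Let $(v_1,v_2)$ be in its kernel, and put $\tilde v_1=\eta_iv_1-\zeta_iG[\sK,\eta_i]v_1$. This equals $v_1$ on the support of $B$. By \eqref{eq:shield},
\[
(\sK\oplus\sK+sB)(\tilde v_1,v_2)=0.
\]
This operator is a convex combination of two operators that are positive in the sense of \eqref{eq:positive}. Hence $\tilde v_1=v_2=0$, so $B(v_1,v_2)=0$ and $v_1\in\Ker\sA$. Conversely, elements of $\Ker\sA$ vanish on the support of $B$, by \eqref{eq:vanish}. So the kernel is constant along the homotopy and the cokernel stays zero. Excision is therefore the derivative of $z\mapsto z'$.

At the background, the same excision passes through invertible operators, so it preserves the chosen orientations. The claim now follows from (O2) and the complex linearity of $D_A$. (The choice of gauge does not affect excision. Passing from variations of $(A,u)$ to variations of $\theta$ and of the gauge changes $R$ by a unipotent factor, and splits off a positive operator $\Delta_A+1$.)

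\smallskip\noindent\emph{Step 5: cancellation.}
Glue the spaces $Y_{\mathsf S}$ along the closed identifications of Step 4. The result is a compact metrizable space $\hat Y$ of dimension at most $n=\dim Y^0_{\mathsf S}$, and it contains each $Y_{\mathsf S}$. Let $\hat X$ be the polyhedron formed by attaching both versions of every piece to the common part. The $\TT$-bundles and the measures $\lambda_z$ glue over $\hat Y$. The bundle $H$ and the dual class of a point of the common part are defined on $\hat X$. Retracting measures onto $\Sym^\ell(\hat X)$, we obtain for small $\eps$ a class $\hat\alpha\in H^*(\hat Y)$ that restricts to $r^*\alpha$ on each $Y_{\mathsf S}$. We may assume that it has degree $n$.

By (a), the open sets $\{e_i<c\}$ cover $\hat Y$. Since $H_c^{n+1}$ vanishes on open subsets of $\hat Y$, the Mayer--Vietoris sequence writes $\hat\alpha=\sum\alpha_i$ with $\alpha_i\in H^n_c(\{e_i<c\})$. By Step 4, $\alpha_i$ has the same value on $[Y_{\mathsf S}]$ and $[Y_{\mathsf S'}]$ whenever $\mathsf S$ and $\mathsf S'$ differ only in $i$. Hence $\sum_{\mathsf S}(-1)^{|\mathsf S|}\langle\alpha_i,[Y_{\mathsf S}]\rangle=0$ for every $i$.
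\end{proof}

\subsection{Invariants of finite order}\label{subsec:poly}
For a closed decorated manifold put
\[
\bc(X)=(\chi,\ \sigma,\ K^2,\ K\cdot L,\ L^2,\ K\cdot H,\ L\cdot H,\ H^2).
\]
These are integrals of local densities, so a modification $\fm$ changes $\bc$ by a vector $\bc(\fm)$ that depends only on the two pieces. We write $\Delta_\fm$ for the change in a function under $\fm$.

\begin{prop}\label{prop:poly}
An invariant of order at most $\ell$ is a polynomial of degree at most $\ell$ in $\bc(X)$.
\end{prop}

\begin{proof}
Any two connected decorated manifolds with the same boundary differ by one modification. To see this, keep a neighborhood of the boundary and of a tree joining its components (or a ball, if the boundary is empty), and replace the rest. This settles the case $\ell=0$.

Next, let $g$ be a function on connected decorated manifolds $Z$ with a fixed boundary, such that $\Delta_\fm\Delta_{\fm'}g=0$ for independent $\fm,\fm'$. We claim that $\Delta_\fm g$ is a linear function of $\bc(\fm)$. By the first paragraph, applied to the complement of the piece, $\Delta_\fm g$ does not depend on the manifold in which $\fm$ is performed. In particular, for closed connected $V$, the number $\gamma(V)=g(Z\#V)-g(Z)$ is independent of $Z$ and additive under connected sum. Every $\fm$ can be performed in some closed $V$: double the piece and join the components of the second copy by tubes. Working in $Z\#V$ gives $\Delta_\fm g=\Delta_\fm\gamma$.

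Bordant closed connected decorated manifolds are related, through connected manifolds, by attaching five-dimensional handles of indices $k=1,\dots,4$. The decoration of a handle is trivial, so each index gives a single modification. It changes $\gamma$ by a constant $a_k$, and $\chi$ by $2(-1)^k$. Cancelling pairs of handles give $a_k+a_{k+1}=0$. Hence $\gamma+\frac12a_1(\chi-2)$ is a homomorphism
\[
\Omega_4^{\mathrm{Spin}^c}(\CC\PP^\infty\times\CC\PP^\infty)\to\RR.
\]
By Thom's computation of rational bordism, it is a linear combination of the last seven entries of $\bc$. This proves the claim.

Now let $J$ have order at most $\ell\ge1$. Fix $\fm_2,\dots,\fm_\ell$, and apply the claim to $g=\Delta_{\fm_2}\cdots\Delta_{\fm_\ell}J$, regarded as a function of the complement of their pieces. Then $\Delta_{\fm_1}\cdots\Delta_{\fm_\ell}J$ is independent of the ambient manifold and linear in $\bc(\fm_1)$, and likewise in each $\bc(\fm_i)$. The vectors $\bc(\fm)$ form a subgroup of $\ZZ^8$, and any list of modifications can be performed independently in a connected sum. So there is a symmetric multilinear form $\mathsf B$ on $\RR^8$ with
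\[
\Delta_{\fm_1}\cdots\Delta_{\fm_\ell}J=\mathsf B(\bc(\fm_1),\dots,\bc(\fm_\ell)).
\]
The invariant $J-\mathsf B(\bc,\dots,\bc)/\ell!$ has order at most $\ell-1$, and we conclude by induction.
\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:proofs}
\begin{proof}[Proof of Theorem \ref{thm:link}]
If $M_\fs$ is empty or $\ell<0$, both sides vanish. Otherwise take $H=\PD[h]$, and expand the class in Proposition \ref{prop:duality} as a universal combination of terms $\langle L,h\rangle^a\alpha$, with $\alpha$ a monomial. By Proposition \ref{prop:reduce}, $I_\fs(\alpha)=\pm SW_X(\fs)I_{\mathrm{mod}}(\alpha)$. By Propositions \ref{prop:order} and \ref{prop:poly}, $I_{\mathrm{mod}}(\alpha)$ is a polynomial of degree at most $\ell$ in
\[
\chi,\ \sigma,\ K^2,\ K\cdot L,\ L^2,\ \langle K,h\rangle,\ \langle L,h\rangle,\ Q_X(h).
\]
That polynomial depends only on $\alpha$, $\ell$, $d$, $n'$, and $n''$. Since $L=\Lambda-K$, these integers and the signs in Lemma \ref{lem:monopole} and Proposition \ref{prop:reduce} are functions of the quantities listed in the theorem.

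The intersection number is thus $SW_X(\fs)$ times a universal polynomial in $\langle K,h\rangle$, $\langle\Lambda,h\rangle$, and $Q_X(h)$, of degree at most $\ell$ in $Q_X(h)$. By Proposition \ref{prop:duality}, it is homogeneous of degree $k$ in $h$. Replacing $h$ by its integer multiples shows that we may discard the terms of all other degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition $\delta<i(\Lambda)$ says that $n_a>0$. If $w$ is good, then \eqref{eq:cobordism}, (O1), and Theorem \ref{thm:link} give a formula of the form \eqref{eq:main} for integral $h$. It extends to real $h$ because both sides are polynomials.

For arbitrary $w$, let $\tilde X=X\#\overline{\CC\PP}{}^2$, with exceptional class $e$ and $e^*=\PD[e]$. The class $\tilde w=w+e^*$ is good, and by definition $D^w_X(z)=D^{\tilde w}_{\tilde X}(ze)$. Blowing up preserves $\chi+\sigma$ and raises $i(\Lambda)$ by one, so $(\tilde X,\Lambda,\tilde w,\delta+1,m)$ satisfies the hypotheses. The spin$^c$ structures on $\tilde X$ are the $\fs_k$, $k\in\ZZ$, with $c_1(\fs_k)=K+(2k-1)e^*$. The level of $\fs_k$ is $\ell-k(k-1)\le\ell$, and
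\[
\tfrac14(\tilde w-\Lambda+c_1(\fs_k))^2=\tfrac14(w-\Lambda+K)^2-k^2.
\]
By the blow-up formula \cite{FS}, $SW_{\tilde X}(\fs_k)$ equals $SW_X(\fs)$ if $k(k-1)\le2d$ and is zero otherwise.

Apply the formula on $\tilde X$ to $h+se$, and take the coefficient of $s$. On the left we obtain $(\delta-2m+1)D^w_X(h^{\delta-2m}x^m)$. On the right we substitute
\[
\langle c_1(\fs_k),h+se\rangle=\langle K,h\rangle-(2k-1)s,\quad
\langle\Lambda,h+se\rangle=\langle\Lambda,h\rangle,\quad
Q_{\tilde X}(h+se)=Q_X(h)-s^2,
\]
and sum over the finitely many $k$ with $k(k-1)\le\min(\ell,2d)$. Each $\fs$ contributes $(-1)^{(w-\Lambda+K)^2/4}SW_X(\fs)$ times a polynomial in $\langle K,h\rangle$, $\langle\Lambda,h\rangle$, and $Q_X(h)$. This polynomial is homogeneous of degree $\delta-2m$ in $h$ and has degree at most $\ell$ in $Q_X(h)$. Its coefficients depend only on $\chi$, $\sigma$, $K^2$, $\Lambda^2$, $K\cdot\Lambda$, $\delta$, and $m$. This is \eqref{eq:main}.
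\end{proof}

\end{document}
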